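\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}{Example}[section]

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\se}{\mathsf e}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Om}{\Omega^{\mathrm{mod}}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QMod}{QMod}
\DeclareMathOperator{\ev}{ev}
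\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Holomorphic Anomaly Equations for Elliptic Fibrations]
{Holomorphic Anomaly Equations for Elliptic Fibrations in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gromov--Witten classes of an elliptic fibration with a section and integral fibres are quasimodular forms, and that they satisfy the holomorphic anomaly equation conjectured by Oberdieck and Pixton. The result holds in every dimension, genus and base degree, as an identity of cycles in Chow groups. We also prove the refinement to lattice quasi-Jacobi forms. The predicted order of the pole at the cusp is correct when the conormal bundle of the section is nef. An example shows that it must be modified in general, and we give the modified bound.
\end{abstract}

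\maketitle
\tableofcontents

\section{Introduction}

Generating series of Gromov--Witten invariants are often modular only up to a controlled error. For Calabi--Yau threefolds the error is described by the holomorphic anomaly equation of Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV}, a quadratic recursion which is solved by Feynman sums over stable graphs. Wang and Zhou \cite{WZ} explained that such recursions are a general property of graph sums, because differentiation in the propagator cuts an edge. They asked for holomorphic anomaly equations for more general targets. Graph sums can be formed for any target, so the essential question is whether the propagator can be chosen to make the vertices modular forms.

For elliptic fibrations there is a precise prediction. It grew out of work on the rational elliptic surface \cite{HST} and on elliptic Calabi--Yau threefolds \cite{KMW,HKK}, and was put in its general form by Oberdieck and Pixton \cite{OP1,OP2}. Let $\pi:X\to B$ be a flat morphism of smooth connected complex projective varieties, whose fibres are integral curves of arithmetic genus one, and let $\iota:B\to X$ be a section. Write $\sigma$ for the class of the section and $L$ for the first Chern class of its conormal bundle. Omitting pull-backs from $B$, put $W=\sigma+L/2$. For $k\in H_2(B,\bZ)$ consider
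\begin{equation}\label{eq:Omega}
\Omega_{g,n,k}(\gamma_1,\dots,\gamma_n)=\sum_{\pi_*\beta=k}q^{W\cdot\beta}\,
\pi_*\Bigl([\Mbar_{g,n}(X,\beta)]^{\vir}\cap\prod_i\ev_i^*\gamma_i\Bigr),
\end{equation}
a series with coefficients in the homology of $\Mbar_{g,n}(B,k)$. Let
\[
\Mod=\bQ[E_4,E_6],\quad C_2=-\frac{E_2}{24},\quad \QMod=\Mod[C_2],\quad
\Delta=q\prod_{j\ge1}(1-q^j)^{24}.
\]
Conjectures A and B of \cite{OP1} say that \eqref{eq:Omega} has coefficients in $\Delta^{-L\cdot k/2}\QMod$, and that
\begin{equation}\label{eq:HAE}
\begin{split}
\frac{d}{dC_2}\Omega_{g,n,k}(\gamma)={}&\gl_*\delta^!\,\Omega_{g-1,n+2,k}(\gamma,1,1)\\
&+\sum\gl_*\delta^!\bigl(\Omega_{g_1,|I|+1,k_1}(\gamma_I,1)\times\Omega_{g_2,|J|+1,k_2}(\gamma_J,1)\bigr)\\
&-2\sum_{i}\psi_i\,\Omega_{g,n,k}(\gamma_1,\dots,\pi^*\pi_*\gamma_i,\dots,\gamma_n).
\end{split}
\end{equation}
Here $\delta$ is the diagonal of $B$, the maps $\gl$ are gluing maps, and the middle sum runs over ordered stable splittings of the genus, the markings and $k$. In \cite{OP2} the conjectures are refined to lattice quasi-Jacobi forms. Oberdieck and Pixton proved them in cohomology for an elliptic curve \cite{OP1}, and for the numerical invariants of the rational elliptic surface \cite{OP2}.

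In this paper we treat all such fibrations. We show that $\Omega$ is a sum over the stable graphs of $\Mbar_{g,n}(B,k)$, with propagator $2C_2$, whose vertices are modular forms for $\mathrm{SL}_2(\bZ)$ with values in Chow groups. It follows that \eqref{eq:HAE} always holds and that $\Omega_{g,n,k}$ has coefficients in
\begin{equation}\label{eq:mu}
\Delta^{\mu(k)}\QMod,\qquad \mu(k)=\min\{W\cdot\beta:\ \beta\text{ effective},\ \pi_*\beta=k\}.
\end{equation}
These are Theorems \ref{thm:mod} and \ref{thm:HAE}. If $L$ is nef, then $\mu(k)=-L\cdot k/2$, as predicted. Example \ref{ex:pole} shows that the predicted exponent can fail otherwise. The quasi-Jacobi refinement is Theorem \ref{thm:Jac}. We do not treat reducible fibres, or the version of the conjectures relative to a divisor.

The proof exhibits $X$ as a fixed component of a $\bC^*$-action on a variety $Z$ which is Fano over $B$. The classes of $Z$ are Laurent polynomials in the fibre Novikov variables. We write them as a graph sum by localization, and separate the contribution of $X$ by a second graph sum with rational coefficients. This gives meromorphic modular forms of level three. The section makes them periodic under $\tau\mapsto\tau+1$, which both lowers the level to one and removes the poles.

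Several ideas come from earlier work. The passage from localization to an $R$-matrix is due to Givental \cite{Gi2}, and was used for toric bundles by Coates, Givental and Tseng \cite{CGT}. Chang, Guo and Li \cite{CGL1,CGL2} derived the Feynman rule of the quintic from the polynomiality of a larger equivariant theory. Fan and Lee \cite{FL} studied hypersurfaces by localization on a blow-up. Here these ideas are carried out over an arbitrary base and at the level of cycles.

Section \ref{sec2} introduces graph sums over $B$. Section \ref{sec3} constructs $Z$ and proves the localization formula, and Section \ref{sec4} contains the genus zero computations. The main theorems and some examples are in Section \ref{sec5}. Elliptic variables are added in Section \ref{sec6}.

\section{Diagrammatics of Stable Maps to the Base}\label{sec2}

This section sets up graph sums whose vertices are cycles on spaces of stable maps to $B$. Chow groups have rational coefficients, and the zero curve class counts as effective.

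\subsection{Correspondences and abstract theories}

A triple $(g,n,k)$ with $k$ effective is \emph{stable} if $k\neq0$ or $2g-2+n>0$. Let $Y$ be a smooth projective variety, possibly disconnected, with a morphism to $B$. A \emph{theory} on $Y$ is a collection of $S_n$-invariant classes
\[
\Theta_{g,n,k}\in A_*\bigl(\Mbar_{g,n}(B,k)\times_{B^n}Y^n\bigr),
\]
indexed by stable triples, with coefficients in some ring of series. Capping with classes $\gamma_i$ on $Y$ and pushing forward to $\Mbar_{g,n}(B,k)$ gives $\Theta_{g,n,k}(\gamma_1,\dots,\gamma_n)$. We use this multilinear notation freely, but up to the end of Section \ref{sec5} all identities hold for the cycles themselves.

The group $\Corr(Y)=A_*(Y\times_BY)$ is an algebra under composition \cite{CH}. It contains $A^*(Y)$ as multiplication operators, and it acts on each input of a theory. Fix an invertible class $\se\in A^*(Y)$, equal to $1$ unless stated otherwise. Let $(\gamma,\gamma')$ be the push-forward of $\gamma\gamma'/\se$ to $B$. The adjoint of $c\in\Corr(Y)$ is $c^*=\se\,c^{\mathrm t}\se^{-1}$, where $c^{\mathrm t}$ is the transpose.

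To \emph{contract} two inputs by $c$, take the refined intersection with the cycle $c\,\se$ on $Y\times Y$ and forget the two points of $Y$. The result lies over the locus where the two markings have the same image in $B$, so the markings can be glued.

\subsection{Sums over stable graphs}

A stable graph of type $(g,n,k)$ is a connected graph $\Gamma$ with $n$ numbered legs and a stable triple $(g_v,n_v,k_v)$ at each vertex. Here $n_v$ is the valence, $\sum k_v=k$, and $\sum g_v+h^1(\Gamma)=g$. There are finitely many graphs of each type.

\begin{Definition}
Let $R\in\Corr(Y)[[z]]$ and $V\in\Corr(Y)[[z,w]]$, with $V(z,w)^*=V(w,z)$. Define a new theory by
\[
\bigl(\cG(R,V)\Theta\bigr)_{g,n,k}=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\gl_{\Gamma*}\Theta_\Gamma .
\]
The class $\Theta_\Gamma$ is obtained by placing $\Theta_{g_v,n_v,k_v}$ at each vertex, applying $R(\psi)$ to the input of each leg, and contracting each edge by $V(\psi,\psi')$. The letter $\psi$ always denotes cotangent classes of stable maps to $B$.
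\end{Definition}

\begin{Lemma}\label{lem:comp}
$\cG(R_2,V_2)\,\cG(R_1,V_1)=\cG\bigl(R_1R_2,\ V_1+R_1(z)V_2R_1(w)^*\bigr)$.
\end{Lemma}

\begin{proof}
Gluing maps preserve cotangent classes, and refined intersections commute with proper push-forward. Hence the left side is a sum over stable graphs whose edges are coloured inner or outer. An inner edge carries $V_1$. An outer edge carries $V_2$, and its two ends pass through $R_1$, as do the legs. Now sum over the colourings.
\end{proof}

Put $R^\dagger(z)=R(-z)^*$. We call $R$ \emph{unitary} if $R^\dagger=R^{-1}$. In that case we set
\[
V_R=\frac{1-R(z)R(w)^*}{z+w}.
\]

\subsection{The anomaly operator}

We regard \eqref{eq:Omega} as a theory $\Omega$ on $X$, by pushing the virtual classes forward to $\Mbar_{g,n}(B,k)\times_{B^n}X^n$. The class $W$ is relatively ample, so the minimum in \eqref{eq:mu} exists. We write
\[
m=L\cdot k/2 .
\]
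All exponents of $q$ in $\Omega_{g,n,k}$ lie in $m+\bZ$.

The correspondence $\kappa=[X\times_BX]$ acts as $\pi^*\pi_*$. From $\sigma^2=-L\sigma$ we get $W^2=L^2/4$, and so
\[
\kappa^2=0,\qquad \kappa W\kappa=\kappa,\qquad \kappa W^2\kappa=0.
\]
Thus $W\kappa$, $\kappa W$ and $p_\perp=1-W\kappa-\kappa W$ are orthogonal idempotents. On their images the operator $\wt=W\kappa-\kappa W$ equals $1$, $-1$ and $0$. In particular $W$ has eigenvalue $1$, and the unit class has eigenvalue $-1$. Decompose each input of a theory on $X$ in this way, and give the resulting component the \emph{weight}
\[
\ell=2g-2+n+\sum_i\wt(\gamma_i).
\]

For a scalar $c$ put
\[
\Phi_c=\cG(1-2cz\kappa,\ 2c\kappa).
\]
By Lemma \ref{lem:comp}, $\Phi_c\Phi_{c'}=\Phi_{c+c'}$. Since $\pi$ is flat, contraction by $\kappa$ means inserting $1$ twice and applying $\delta^!$. Only graphs with at most one edge contribute to the derivative at $c=0$. Therefore
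\begin{equation}\label{eq:K}
\frac{d}{dc}\Phi_c\Theta=K(\Phi_c\Theta),
\end{equation}
where $K(\Omega)$ denotes the right side of \eqref{eq:HAE}. This is the edge-cutting recursion of \cite{WZ} in the present setting. Our task is to prove that
\[
\Om:=\Phi_{-C_2}\Omega
\]
is modular.

\section{Realization by Localization on a Blow-Up}\label{sec3}

We now construct a theory which is polynomial for reasons of dimension, and express it as a graph sum in which $X$ occurs at the vertices.

\subsection{The blow-up}

The section meets each fibre at a smooth point. So $X$ is a Weierstrass cubic
\[
f=y_2^2y_0-y_1^3-f_4y_1y_0^2-f_6y_0^3=0
\]
in a $\bP^2$-bundle $P\to B$. Let $a$ be the class of the coordinate $y_1$. Then $y_0,y_1,y_2,f$ have classes $a-2L$, $a$, $a+L$, $3a$. On $X$ we have
\begin{equation}\label{eq:aX}
a=3W+L/2,\qquad (a-2L)(a+L)=0 .
\end{equation}

Adjoin a coordinate $y_3$, a section of the same line bundle as $y_1$, to obtain a $\bP^3$-bundle. Let $\bC^*$ scale $y_3$, so that its equivariant class is $a+\lambda$. Let $Z$ be the blow-up of this bundle along $X=\{f=y_3=0\}$. It is the smooth hypersurface
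\[
y_4f=y_5y_3
\]
in a $\bP^1$-bundle with coordinates $y_4,y_5$. If $s$ is the class of $y_4$, then $y_5$ has class $s+2a-\lambda$ and the equation has class $s+3a$. The fixed locus is $F=P\sqcup X\sqcup B$, as follows:
\begin{equation}\label{eq:fixed}
\begin{array}{lll}
P:&y_3=y_4=0,&\quad s=\lambda-2a;\\
X:&y_3=y_5=0,&\quad s=0;\\
B:&y_0=y_1=y_2=0,&\quad s=0,\ a=-\lambda .
\end{array}
\end{equation}
Let $N$ be the normal bundle of $F$ and $\se$ its equivariant Euler class. On $X$, the bundle $N$ is a sum of line bundles of classes $a+\lambda$ and $2a-\lambda$.

From now on we set $\lambda=1$. The localization theorem identifies equivariant classes, correspondences and theories on $Z$ with ordinary ones on $F$, where the pairing on $F$ is twisted by $\se$.

Let $\Omega^Z$ be the equivariant Gromov--Witten theory of $Z$ over $B$. We weight a curve class $\beta$ by
\[
v^{a\cdot\beta}u^{s\cdot\beta}=r^{a\cdot\beta}u^{(s+2a)\cdot\beta},\qquad v=ru^2 .
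\]
Let $\fm$ be the maximal ideal of $\bQ[[r,u]]$. The infinite sums below converge $\fm$-adically.

\begin{Lemma}\label{lem:poly}
Each $\Omega^Z_{g,n,k}$ is a Laurent polynomial in $r$ and $u$.
\end{Lemma}

\begin{proof}
The classes $a$ and $s+2a$ are globally generated over $B$, and their sum is relatively ample. So for fixed $k$ both exponents are bounded below, and finitely many $\beta$ have given exponents. By adjunction, $c_1(Z)$ is $a+(s+2a)$ plus a class from $B$. Hence the virtual dimension grows with the sum of the exponents. But the equivariant Chow groups of $\Mbar_{g,n}(B,k)\times_{B^n}Z^n$ vanish above the dimension of this space.
\end{proof}

\subsection{The theory of the fixed locus}

Write $\Psi$ for cotangent classes of stable maps to $F$ or $Z$. Let $t(z)\in A^*(F)[[z]]$ have coefficients in $\fm$. Define a theory $\Omega^t$ on $F$ by pushing forward
\begin{equation}\label{eq:twisted}
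\sum_{\beta,\,l}\frac{v^{a\cdot\beta}u^{s\cdot\beta}}{l!}\,
\frac{[\Mbar_{g,n+l}(F,\beta)]^{\vir}}{e(N_{g,n+l,\beta})}\cap\prod_{i>n}\ev_i^*t(\Psi_i).
\end{equation}
Here $N_{g,n+l,\beta}$ is the index bundle of $N$, and the last $l$ markings are forgotten. The same sum for $(g,n,k)=(0,2,0)$, pushed to $F\times_BF$, defines a two-point bracket $\langle\ ,\ \rangle^t$. Let $\langle\ ,\ \rangle^Z$ be the two-point bracket of $Z$ in genus zero and base degree zero. In both cases define $S$ by
\[
(S(z)\gamma,\gamma')=(\gamma,\gamma')+\Bigl\langle\frac{\gamma}{z-\Psi},\gamma'\Bigr\rangle ,
\]
and put $J=(S^Z)^*1$. Each Novikov coefficient of $S^t$ is a polynomial in $1/z$. Each coefficient of $S^Z$ is rational in $z$, and we expand it at $z=0$. The symbol $[\ ]_+$ discards negative powers.

We use four standard facts \cite{KM,Gi2}. They follow from the axioms for virtual classes \cite{Be} and from relations among divisors on stacks of prestable curves, so they hold for cycles.

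\begin{enumerate}
\item[(a)] In genus zero, $\Psi_1+\Psi_2$ is the sum of the boundary divisors separating the two markings. Hence
\[
(z+w)\Bigl\langle\frac\gamma{z-\Psi},\frac{\gamma'}{w-\Psi}\Bigr\rangle=(S(z)\gamma,S(w)\gamma')-(\gamma,\gamma').
\]
In particular $S^t$ and $S^Z$ are unitary.
\item[(b)] For $i\le n$, the class $\Psi_i-\psi_i$ is the sum of the divisors where $i$ lies on a piece of genus zero and base degree zero that carries no other marking $\le n$. Hence an insertion $b(\Psi_i)$ in \eqref{eq:twisted} may be replaced by $[S^tb]_+(\psi_i)$.
\item[(c)] Suppose $t-z=[e^{c/z}(t'-z)]_+$ with $c\in\fm$. Then the string equation gives $\Omega^t=\Omega^{t'}$ and $S^t=e^{-c/z}S^{t'}$.
\item[(d)] Put $\theta_a=v\partial_v$ and $\theta_s=u\partial_u$ in the coordinates $(v,u)$. Let $\star$ be the quantum product of $Z$ in base degree zero. Then
\[
z\theta_DS^Z=(D\star)S^Z-S^ZD\qquad(D=a,s).
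\]
Consequently $(z\theta_D+D)\circ(S^Z)^*=(S^Z)^*\circ(z\theta_D+D\star)$.
\end{enumerate}

\subsection{Localization as a graph sum}

\begin{Proposition}\label{prop:loc}
Put $t(z)=z-[zJ(-z)]_+$. There is a unitary series $R(z)$ in nonnegative powers of $z$, congruent to $1$ modulo $\fm$, such that
\[
S^t=R\,S^Z,\qquad \Omega^Z=\cG(R,V_R)\,\Omega^t .
\]
\end{Proposition}

\begin{proof}
We apply virtual localization \cite{GP}. A finite cover of $\bC^*$ acts on the domain of a fixed stable map. Call a component \emph{moving} if the action on it is nontrivial. A moving component is rational, has at most two special points, and maps into a fibre of $Z\to B$. The other components map to $F$. Call a connected component of their union a \emph{vertex}.

A node joining a vertex to a moving component has nonzero smoothing weight, so it persists in connected families of fixed maps. By the splitting axiom, the localization contribution factors at such a node. The two sides are joined by the twisted pairing of $F$ and the factor $1/(-\Psi-\Psi')$.

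In genus zero and base degree zero, let $\langle\cdots\rangle'$ be the part of the localization sum in which every marking that carries a denominator lies on a moving component. At such a marking $\Psi$ is invertible. So we can define power series $t$, $\mathcal L$, $\mathcal E$ by
\begin{gather*}
(\gamma,t(z))=\Bigl\langle\frac\gamma{-z-\Psi}\Bigr\rangle',\qquad
(\gamma,\mathcal L(z)\gamma')=(\gamma,\gamma')+\Bigl\langle\frac\gamma{-z-\Psi},\gamma'\Bigr\rangle',\\
(\gamma,\mathcal E(z,w)\gamma')=\Bigl\langle\frac\gamma{-z-\Psi},\frac{\gamma'}{-w-\Psi}\Bigr\rangle' .
\end{gather*}
At a marking on a vertex, $\Psi$ is nilpotent and $1/(z-\Psi)$ has only negative powers of $z$. The string equation gives $(\gamma,zJ(z))=(\gamma,z)+\langle\gamma/(z-\Psi)\rangle^Z$. Hence $t$ is the series in the statement.

Let $(g,n,k)$ be stable. Stabilization over $B$ contracts all moving components. Consider the vertices which it does not contract entirely, and cut the curve where they meet moving components. Each remaining piece has genus zero and base degree zero, and is of one of three kinds:
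\begin{itemize}
\item attached once and unmarked, contributing $t$;
\item attached once and carrying one marking, contributing $\mathcal L-1$;
\item attached twice and unmarked, contributing $\mathcal E$.
\end{itemize}
The chosen vertices and the pieces of the third kind form a stable graph. The map to $\Mbar_{g,n}(B,k)$ factors through its gluing map. Conversely, all such configurations occur. By (b) we obtain $\Omega^Z=\cG(R,V)\Omega^t$ with
\[
R=[S^t\mathcal L]_+,\qquad V=[S^t(z)\,\mathcal E(z,w)\,S^t(w)^*]_+ .
\]

It remains to identify $R$ and $V$. Taking a residue in $w$ in (a) gives, for any power series $b$,
\begin{equation}\label{eq:end}
(\gamma,b(-z))+\Bigl\langle\frac\gamma{z-\Psi},b(\Psi)\Bigr\rangle^t=\bigl(S^t(z)\gamma,\,[S^tb]_+(-z)\bigr).
\end{equation}
Compute $(S^Z(z)\gamma,\gamma')$ by localization. The first marking lies on a moving component or on a vertex, and the total is the left side of \eqref{eq:end} for $b=\mathcal L\gamma'$. Hence $S^Z=R^\dagger S^t$. Since $S^Z$ and $S^t$ are unitary, so is $R$.

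Next compute the bracket of $Z$ with two denominators. Either both markings lie on one vertex, or they are separated by a piece contributing $\mathcal E$. In the second case \eqref{eq:end} applies at both ends. Thus
\[
\Bigl\langle\frac\gamma{z-\Psi},\frac{\gamma'}{w-\Psi}\Bigr\rangle^Z-
\Bigl\langle\frac\gamma{z-\Psi},\frac{\gamma'}{w-\Psi}\Bigr\rangle^t
=\bigl(S^t(z)\gamma,\,V(-z,-w)S^t(w)\gamma'\bigr).
\]
Together with (a) and $S^Z=R^\dagger S^t$, this gives $V=V_R$.
\end{proof}

\section{Computations in Genus Zero}\label{sec4}

Let $p_X\in\Corr(F)$ be the projector onto $X$. In this section we show that $R^{-1}p_XR$ is rational in $r,u$, and we find the leading terms of $R$ and $\Omega^t$ on $X$.

\subsection{Reduction to matrices}

Let $\mathsf A\subset A^*(B)$ be the algebra generated by $L$. Let $\mathsf H\subset A^*(F)$ be the free $\mathsf A$-module with basis $1,a,a^2$ on $P$, $1,W$ on $X$, and $1$ on $B$. The untwisted pairing is perfect on $\mathsf H$. So the products $\gamma\times_B\gamma'$ of its elements span a copy of $\End_{\mathsf A}(\mathsf H)$ in $\Corr(F)$, with unit $1-p_\perp$. Put
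\[
\fA=\End_{\mathsf A}(\mathsf H)\times\mathsf A\,p_\perp\subset\Corr(F).
\]
This is a finite-dimensional algebra, and its second factor is commutative.

\begin{Lemma}\label{lem:alg}
The operators $a,s,\se$ and the coefficients of $a\star$, $s\star$, $S^Z$ and $R$ lie in $\fA$. Moreover $p_\perp R=p_\perp$.
\end{Lemma}

\begin{proof}
The pair $(f_4,f_6)$ defines a map from $B$ to $\mathcal W=[\mathbb A^2/\mathbb G_m]$. Both $X$ and $Z$ are pulled back from flat families $\mathcal X,\mathcal Z$ over $\mathcal W$ with smooth total spaces. A curve of genus zero has $H^1(\cO)=0$. Hence the spaces of genus zero stable maps into fibres, and their virtual classes, commute with this base change. So we must show that correspondences on $F$ pulled back from $\mathcal W$ lie in $\fA$.

The section of $\mathcal X$ is a quotient of $\mathbb A^2$, and its complement is a quotient of $\mathbb A^3$. Thus $1$ and $\sigma$ span $A^*(\mathcal X)$ over $\bQ[L]$. With the projective bundle formula, this settles all components of $F\times_BF$ except $X\times_BX$.

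Away from the two sections, $\mathcal X\times_{\mathcal W}\mathcal X$ carries affine coordinates $(y_1,y_2)$ and $(y_1',y_2')$. The divisor of $y_1-y_1'$ is the sum of the diagonal and the graph of inversion. On its complement one can solve for $f_4,f_6$, so the complement is open in a quotient of $\mathbb A^4$. By excision, the Chow group is spanned over $\bQ[L]$ by the diagonal and the products of $1$ and $\sigma$. This proves the first assertion, except for $R$.

The equation $S^t=RS^Z$ determines $R$ and $S^t$ order by order in $\fm$, by separating nonnegative and negative powers of $z$. So $R$ also has coefficients in $\fA$. On the commutative factor, (d) gives $S^Z=\exp(c/z)$ with $c$ independent of $z$. There the factorization is $R=1$, $S^t=S^Z$.
\end{proof}

\subsection{Rationality of the projector}

Write $(D)_j=\prod_{i=1}^j(D+iz)$ for $j\ge0$, and $1/(D)_j=\prod_{i=j+1}^0(D+iz)$ for $j<0$. Put
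\begin{equation}\label{eq:I}
I(z)=\sum_{d\ge0,\ j\ge-2d}\frac{v^du^j\,(s+3a)_{j+3d}}{(a-2L)_d\,(a)_d\,(a+L)_d\,(a+1)_d\,(s)_j\,(s+2a-1)_{j+2d}} .
\end{equation}
The variety $Z$ is a hypersurface in a bundle of toric fourfolds. Its class and its anticanonical class are both ample on the fibres. Givental's equivariant mirror theorem \cite{Gi1} identifies the Euler-twisted $J$-function of such a fourfold with its hypergeometric series, up to a change of variables read from the terms $z^0$ and $z^{-1}$ at $z=\infty$. Here $I=1+u/z+O(z^{-2})$. Specialize the equivariant parameters to the above multiples of $L$ and $\lambda$, and restrict to $Z$ by \cite{KKP}. This gives
\begin{equation}\label{eq:mirror}
J=e^{-u/z}I .
\end{equation}

Define
\[
x=\frac{ru^2}{(1+u)^3},\qquad \cR=\bQ\Bigl[r,u,\frac1{1+u},\frac1{1-27x}\Bigr]\subset\bQ[[r,u]].
\]

\begin{Proposition}\label{prop:Pi}
The coefficients $\Pi_j$ of $\Pi=R^{-1}p_XR=\sum_{j\ge0}\Pi_jz^j$ lie in $\fA\otimes\cR$.
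\end{Proposition}

\begin{proof}
On the second factor of $\fA$ we have $\Pi=1$, so we work in $\End_{\mathsf A}(\mathsf H)$. Both $S^t$ and multiplication by classes commute with $p_X$. Hence $\Pi=S^Zp_X(S^Z)^{-1}$, and (d) gives
\begin{equation}\label{eq:flat}
z\theta_D\Pi=[D\star,\Pi]\qquad(D=a,s).
\end{equation}

By Lemma \ref{lem:poly}, the operators $\hat a=a\star$ and $\hat s=u+s\star$ are polynomial in $r,u$. Compare the term $(d,j)$ of \eqref{eq:I} with the terms $(d+1,j-2)$ and $(d,j+1)$. This gives two differential equations for $I$. By \eqref{eq:mirror} and (d), their symbols at $z=0$ are relations in the quantum ring:
\begin{equation}\label{eq:rel}
\begin{split}
(\hat a-2L)\,\hat a\,(\hat a+L)(\hat a+1)&=r\hat s^2(\hat s+3\hat a),\\
\hat s\,(\hat s+2\hat a-1)&=u(\hat s+3\hat a).
\end{split}
\end{equation}

Regard \eqref{eq:rel} with $L=0$ as equations in two unknowns. Their leading forms have no nontrivial common zero, so they define a finite flat scheme over $\cR$. Near the origin the second equation gives $\hat s=-3u\hat a/(1+u)+O(\hat a^2)$. The first then becomes
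\[
(1-27x)\,\hat a^3+O(\hat a^4)=0 .
\]
So the origin has multiplicity three in every fibre, and it supports a connected component of the scheme. The corresponding idempotent lifts over the nilpotent $L$. Evaluating it on $\hat a,\hat s$ gives an idempotent $\epsilon\in\End_{\mathsf A}(\mathsf H)\otimes\cR$.

By \eqref{eq:fixed}, $\epsilon\equiv p_X\equiv\Pi_0$ modulo $\fm$. By \eqref{eq:flat}, $\Pi_0$ commutes with $\epsilon$. Commuting idempotents that are congruent modulo $\fm$ are equal, so $\Pi_0=\epsilon$.

We proceed by induction on $j$, using blocks with respect to $\epsilon$. The equation $\Pi^2=\Pi$ expresses the diagonal blocks of $\Pi_j$ as polynomials in $\Pi_0,\dots,\Pi_{j-1}$. For the off-diagonal blocks we use $[D\star,\Pi_j]=\theta_D\Pi_{j-1}$. On off-diagonal operators the map
\[
Y\longmapsto([a\star,Y],\,[s\star,Y])
\]
is injective at every point of $\operatorname{Spec}\cR$, because an operator commuting with $\hat a$ and $\hat s$ commutes with $\epsilon$. It is a map of finite projective $\cR$-modules, so it has a left inverse. Hence $\Pi_j$ has coefficients in $\cR$.
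\end{proof}

\subsection{Modular forms of level three}

Put $\vartheta=x\,d/dx$ and $\mathcal D=(1-27x)\vartheta^2-27x\vartheta-6x$. The equation $\mathcal Dh=0$ has the solutions
\[
\varpi=\sum_{d\ge0}\frac{(3d)!}{d!^3}x^d,\qquad \varpi\log q=3\varpi\log x+O(x).
\]
The second formula defines $q$ in terms of $x$. Write $q=e^{2\pi i\tau}$, and let $\Gamma^0(3)\subset\mathrm{SL}_2(\bZ)$ consist of the matrices whose upper right entry is divisible by $3$.

We recall the classical uniformization \cite{BB,BBG}. The function $x(\tau)$ is a Hauptmodul for $\Gamma^0(3)$. It equals $0$ and $1/27$ at the two cusps, and its pole is the elliptic point of order three. The function $\varpi=\sum_{i,j\in\bZ}q^{(i^2+ij+j^2)/3}$ transforms with weight one under $\tau\mapsto\tau/(\tau+1)$. Finally,
\begin{equation}\label{eq:level3}
\Delta=x^3(1-27x)\varpi^{12},\qquad \vartheta\log q=\frac3{(1-27x)\varpi^2}.
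\end{equation}
Since $q\,d\log\Delta/dq=-24C_2$, the logarithmic derivative of the first identity is
\begin{equation}\label{eq:C2}
(1-27x)\,\vartheta\log\varpi=-\frac{6C_2}{\varpi^2}-\frac{1-36x}4 .
\end{equation}

\subsection{Leading terms on the elliptic fibration}

Give degree $1$ to $z$, degree $0$ to $r$ and $u$, and degree $j$ to $A^j(X)$ and to correspondences which raise codimension by $j$. Since $c_1(X)$ is pulled back from $B$, the virtual dimension of $\Mbar_{g,n}(X,\beta)$ depends only on $(g,n,k)$. The degree of a cycle on $\Mbar_{g,n}(B,k)\times_{B^n}X^n$ is this virtual dimension minus its dimension.

Put $\varphi=\varpi/(1+u)$. Using the classes $1$ and $a$ on all of $F$, define two elements of $\mathsf H[z]\otimes\cR$:
\[
e_0=1+u,\qquad e_1=(1+u)\Bigl(\frac{1-27x}3\,a-\frac L6-\frac{1-36x}{12}\,z\Bigr).
\]

\begin{Lemma}\label{lem:lead}
With dots denoting terms of higher degree, we have
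\begin{gather}
\Omega^t_{g,n,k}\big|_X=(-1)^{1-g}\varphi^{2-2g-n}\Bigl(\frac x{1-27x}\Bigr)^m\Omega_{g,n,k}+\cdots,\label{eq:leadO}\\
p_XR\,e_0=\varpi+\cdots,\qquad p_XR\,e_1=\varpi^{-1}(W+2C_2z)+\cdots.\label{eq:leadR}
\end{gather}
\end{Lemma}

\begin{proof}
On $X$ we have $s=0$, so only $j\ge0$ contributes to \eqref{eq:I}, and $(s)_j=j!\,z^j$. Also $(a+1)_d(2a-1)_{j+2d}=(-1)^j+\cdots$. Hence $I|_X$ has no terms of negative degree. Summing over $j$ by the binomial theorem, we find that its part of degree zero is
\[
I^0=(1+u)^{-1-3a/z}\sum_{d\ge0}\frac{x^d\,(3a)_{3d}}{(a-2L)_d(a)_d(a+L)_d}.
\]

Put $\varepsilon=L/z$. By \eqref{eq:aX}, the function $h=(1+u)v^{a/z}I^0$ of $x$ satisfies
\[
(\mathcal D-\varepsilon\vartheta-2\varepsilon^2)h=0 .
\]
The substitution $h=(x/(1-27x))^{\varepsilon/2}\tilde h$ turns this into $\mathcal D\tilde h=O(\varepsilon^2)$. Since $\tilde h=x^{3W/z}(1+O(x))$, we get $\tilde h=\varpi(1+W\log q/z)+O(z^{-2})$. Thus
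\begin{equation}\label{eq:rho}
I^0=\varphi\Bigl(1+\frac\rho z+O(z^{-2})\Bigr),\qquad
a\log v+\rho=W\log q+\frac L2\log\frac x{1-27x}.
\end{equation}

By \eqref{eq:mirror} and (c), on $X$ we may replace $t$ by
\[
t'=z-[zI(-z)]_+=(1-\varphi)z+\varphi\rho+\cdots,
\]
and $S^t=e^{-u/z}S^{t'}$. The inverse Euler class in \eqref{eq:twisted} is $(-1)^{2a\cdot\beta+1-g}+\cdots$. Each extra marking raises the virtual dimension by one, and all terms of $t'$ have degree at least one. So $\Omega^{t'}$ and $S^{t'}$ have no terms of negative degree. In degree zero, the dilaton and divisor equations replace the extra markings by the factor $\varphi^{2-2g-n}e^{\rho\cdot\beta}$. With \eqref{eq:rho} this proves \eqref{eq:leadO}.

Next, $R=S^t(S^Z)^\dagger$. By (d) and \eqref{eq:mirror},
\[
p_XR\,1=S^{t'}(z)\,I(-z)|_X,\qquad p_XR\,a=S^{t'}(z)\,(a-z\theta_a)I(-z)|_X .
\]
These series begin in degrees zero and one, and they contain no negative powers of $z$. Write the degree zero part of $S^{t'}$ as $1+S_1/z+O(z^{-2})$. The first equation gives $p_XR\,1=\varphi+\cdots$ and $S_1(1)=\rho$. The second then gives
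\[
p_XR\,a=\varphi\,(a+\theta_a\rho-z\,\vartheta\log\varpi)+\cdots.
\]
By \eqref{eq:level3}, \eqref{eq:C2} and \eqref{eq:rho}, this leading term equals
\[
\frac{\varphi}{1-27x}\Bigl(\frac{3(W+2C_2z)}{\varpi^2}+\frac L2+\frac{1-36x}4\,z\Bigr),
\]
and \eqref{eq:leadR} follows.
\end{proof}

\section{The Holomorphic Anomaly Equation}\label{sec5}

We first extract $\Om$ from $\Omega^Z$ by a graph sum with rational coefficients. We then pass from level three to level one.

\subsection{Rationality of the vertices}

\begin{Proposition}\label{prop:rat}
Let $n\ge1$. The weight $\ell$ component of $\Om_{g,n,k}$ is a finite linear combination of cycles with coefficients in
\[
\Bigl(\frac x{1-27x}\Bigr)^{-m}\varpi^\ell\ \bQ\Bigl[x,\frac1x,\frac1{1-27x}\Bigr].
\]
\end{Proposition}

\begin{proof}
Let $\Xi\in\fA[z]\otimes\cR$ send the basis vectors $1,W$ on $X$ to $e_0,e_1$, kill the other four basis vectors, and satisfy $\Xi p_\perp=p_\perp$. By Lemmas \ref{lem:alg} and \ref{lem:lead}, the correspondence $G=p_XR\,\Xi$ on $X$ satisfies
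\[
G=G_0+\cdots,\qquad G_0=(1+2C_2z\kappa)\,\varpi^{-\wt},
\]
where $G_0$ has degree zero.

The series $G_0$ is unitary for the untwisted pairing, and $\se|_X=-1+\cdots$. Hence
\[
M=G^\dagger G=\Xi^\dagger\,\Pi\,\Xi
\]
is the identity of $X$ plus terms of positive degree. Its coefficients lie in $\fA\otimes\cR$ by Proposition \ref{prop:Pi}. Degrees of correspondences are bounded, so the binomial series for $M^{-1/2}$ converges $z$-adically. Replace $\Xi$ by $\Xi M^{-1/2}$. Then $G$ is unitary on $X$, its leading term is still $G_0$, and $\Xi$ still has coefficients in $\fA\otimes\cR$.

Put $R'=\Pi\,\Xi=R^{-1}G$. We have $R'R'^\dagger=\Pi=\Pi^\dagger$. So the numerator of
\[
V'=\frac{1-R'(z)R'(w)^*-(1-\Pi(z))(1-\Pi(w))^*}{z+w}
\]
vanishes at $w=-z$, and $V'$ is a power series with coefficients in $\fA\otimes\cR$. By Lemma \ref{lem:poly}, every class of the theory
\[
\Theta=\cG(R',V')\,\Omega^Z
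\]
is a finite combination of cycles with coefficients in $\cR[1/(ru)]$.

On the other hand, Lemma \ref{lem:comp} and Proposition \ref{prop:loc} give $\Theta=\cG(G,V'')\Omega^t$ with
\[
V''=\frac{1-G(z)G(w)^*-(1-p_X)R(z)R(w)^*(1-p_X)}{z+w}.
\]
In this sum each vertex lies on a single component of $F$. All legs end on $X$, and no edge joins $X$ to $P\sqcup B$. The graphs are connected and $n\ge1$, so all vertices lie on $X$. Thus $\Theta=\cG(G,V_G)(\Omega^t|_X)$ for $n\ge1$.

Now take the part of degree zero. The vertices are given by \eqref{eq:leadO}, the legs by $G_0$, and the edges by $-2C_2\kappa$, with an extra sign on each edge from $\se$. These signs and the factors $(-1)^{1-g_v}$ multiply to $(-1)^{1-g}$. The numbers $2g-2+n$ and $m$ are additive over the vertices. In weight $\ell$ we therefore obtain
\[
(-1)^{1-g}(1+u)^{2g-2+n}\cdot\Bigl(\frac x{1-27x}\Bigr)^m\varpi^{-\ell}\,\Om_{g,n,k}.
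\]
The part after the dot is a Laurent series in $x$ alone. We have shown that it becomes a polynomial in $x,u$ after multiplication by powers of $x$, $1-27x$, $u$ and $1+u$. The last two factors are then unnecessary.
\end{proof}

\subsection{Modularity and the anomaly equation}

Subscripts on $\Mod$ and $\QMod$ denote weights. We abbreviate $\mu=\mu(k)$ and $A_*=A_*(\Mbar_{g,n}(B,k)\times_{B^n}X^n)$.

\begin{Theorem}\label{thm:mod}
For every stable $(g,n,k)$, the weight $\ell$ component of $\Om_{g,n,k}$ lies in $A_*\otimes\Delta^{\mu}\Mod_{\ell-12\mu}$.
\end{Theorem}

\begin{proof}
Suppose first that $n\ge1$. Apply a linear functional on $A_*$ to this component of $\Delta^m\Om_{g,n,k}$, and call the result $h$. Since $2m$ is an integer, Proposition \ref{prop:rat} and \eqref{eq:level3} give
\[
h\in\varpi^{\ell+12m}\,\bQ[x,\,1/x,\,1/(1-27x)].
\]
So $h$ is meromorphic on the upper half plane, and it transforms with weight $\ell+12m$ under $\tau\mapsto\tau/(\tau+1)$. Its poles lie among the elliptic points of order three of $\Gamma^0(3)$.

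The expansion of $h$ contains only integer powers of $q$, so $h(\tau+1)=h(\tau)$. The two matrices just used generate $\mathrm{SL}_2(\bZ)$. Hence $h$ is modular for the full group, and its set of poles is invariant under $\mathrm{SL}_2(\bZ)$. If this set were nonempty, it would contain $e^{2\pi i/3}$. But this point is not elliptic for $\Gamma^0(3)$, because the noncentral matrices fixing it have upper right entry $\pm1$. So $h$ has no poles.

By the definition of $\Phi_{-C_2}$, all exponents of $q$ in $\Om_{g,n,k}$ are at least $\mu$. Therefore $\Delta^{-m-\mu}h$ is holomorphic at the cusp and belongs to $\Mod_{\ell-12\mu}$.

Now let $n=0$, and let $p:\Mbar_{g,1}(B,k)\to\Mbar_{g,0}(B,k)$ be the universal curve. We claim that
\[
p^*\Om_{g,0,k}=\Om_{g,1,k}(1).
\]
Inserting $1$ in $\Omega$ is flat pull-back to the universal curve. The operator $\kappa$ kills $1$, and the edges of $\Phi_c$ carry no cotangent classes. So the two graph sums agree, apart from graphs on the right whose leg lies on a vertex of type $(0,3,0)$. These vanish because $\Omega_{0,3,0}(1,1,1)=\pi_*1=0$. Finally, $p^*$ has a left inverse: cap with a relatively ample rational divisor of degree one and push forward. Both sides have weight $2g-2$, so the theorem follows from the case $n=1$.
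\end{proof}

\begin{Theorem}\label{thm:HAE}
Let $\pi:X\to B$ be an elliptic fibration of smooth projective varieties with a section and integral fibres. For every stable $(g,n,k)$, the weight $\ell$ component of $\Omega_{g,n,k}$ lies in
\[
A_*\otimes\Delta^{\mu(k)}\QMod_{\ell-12\mu(k)},
\]
and the holomorphic anomaly equation \eqref{eq:HAE} holds in $A_*$. If $L$ is nef, then $\mu(k)=-L\cdot k/2$.
\end{Theorem}

\begin{proof}
We have $\Omega=\Phi_{C_2}\Om$. In this graph sum each edge, and each leg carrying $\kappa$, lowers the total weight of the vertices by two and supplies one factor $C_2$. Also $\sum_v\mu(k_v)-\mu(k)$ is a nonnegative integer. So the first claim follows from Theorem \ref{thm:mod}. The vertices are killed by $d/dC_2$, and hence \eqref{eq:K} gives \eqref{eq:HAE}.

Suppose $L$ is nef. The class $\sigma+L$ has degree zero on curves in the section. On other irreducible curves both of its terms are nonnegative. Thus $W\cdot\beta=(\sigma+L)\cdot\beta-m\ge-m$, with equality for $\beta=\iota_*k$.
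\end{proof}

The cycle class map gives the same statements in homology, for arbitrary insertions $\gamma_i\in H^*(X)$.

\begin{Corollary}
The theory $\Omega$ is determined recursively by the coefficients of $q^d$ with $d\le\ell/12$ in its components of weight $\ell$.
\end{Corollary}

\begin{proof}
Order the components lexicographically by the degree of $k$, then $g$, $n$ and $\ell$. In each component, $\Om-\Omega$ involves only earlier components. An element of $\Delta^\mu\Mod_{\ell-12\mu}$ is determined by its coefficients with $d\le\ell/12$, by the valence formula.
\end{proof}

\subsection{Examples}

\begin{Example}
For $(g,n,k)=(0,3,0)$ there are no edges and $\psi_i=0$, so $\Omega=\Om$. The inputs $W,W,W$ have weight $4$, and $\pi_*W^3=L^2/4$. Hence
\[
\Omega_{0,3,0}(W,W,W)=\tfrac14L^2E_4=\tfrac14L^2+60L^2q+\cdots
\]
over any base. For a Calabi--Yau threefold, $60L^2=-\chi(X)$ is the familiar number of rational curves in the fibre class.

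For the rational elliptic surface with $k=[\bP^1]$ and $g=n=0$, we have $\ell=-2$ and $\mu=-1/2$. The theorem returns the known series $E_4/\Delta^{1/2}$ of \cite{HST}.
\end{Example}

\begin{Example}\label{ex:pole}
Let $B=\bP(\cO\oplus\cO(6))$ over $\bP^3$. Let $h$ be the hyperplane class, and $D$ the section with normal bundle $\cO(-6)$. Choose a smooth $D'\in|5D+30h|$ disjoint from $D$. Take $L=D+5h$ and $f_4=0$, and let $f_6$ be the equation of $D+D'$. The resulting $X$ is smooth, and its fibres are smooth or cuspidal.

Let $k$ be the class of a line in $D$. Then $L\cdot k=-1$, and $\Mbar_{0,0}(B,k)$ is the Grassmannian of lines in $D$. Over such a line the normalization of $X$ is the first Hirzebruch surface. The cusps form its negative section, and $\sigma$ is a section disjoint from it. So $\sigma\cdot\beta\ge0$ for curves over $k$, with equality only for lines in the locus of cusps over $D$. Hence $\mu(k)=-1/2$.

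This locus is a $\bP^3$ with normal bundle $\cO(-2)\oplus\cO(-3)$. The coefficient $c$ of $q^{-1/2}$ is the Euler class of the rank three bundle with fibre $H^1(\cO(-2)\oplus\cO(-3))$. The dual bundle is ample, so $c\ne0$ in homology. Theorem \ref{thm:mod} gives
\[
\Omega_{0,0,k}=c\,E_4\,\Delta^{-1/2}.
\]
This series does not lie in $\Delta^{-L\cdot k/2}\QMod=\Delta^{1/2}\QMod$.
\end{Example}

\section{A Generalization to Jacobi Forms}\label{sec6}

In this section we work in homology and keep track of the remaining divisor classes of $X$. Let $\Lambda$ be the lattice of classes $\alpha$ in the N\'eron--Severi group modulo torsion with $\pi_*\alpha=0$ and $\iota^*\alpha=0$. When $H^{2,0}(X)=0$, it accounts for all of $H^2(X)$ beyond $\sigma$ and $H^2(B)$, as in \cite{OP2}. Put
\[
Q_k(\alpha,\alpha')=-k\cdot\pi_*(\alpha\alpha'),\qquad T_\alpha=\alpha\kappa-\kappa\alpha .
\]
Then $T_\alpha\kappa=\kappa T_\alpha=0$ and $T_\alpha T_{\alpha'}=-\pi_*(\alpha\alpha')\kappa$, and $T_\alpha$ lowers $\wt$ by one. For $\zeta\in\Lambda\otimes\bC$, let $\Omega(\tau,\zeta)$ be the series \eqref{eq:Omega} with an extra factor $e^{2\pi i\zeta\cdot\beta}$. We write $\Theta\circ U$ for a theory $\Theta$ with $U$ applied to every input.

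\subsection{Convergence}

\begin{Lemma}\label{lem:conv}
Each $\Omega_{g,n,k}(\tau,\zeta)$ converges for $\im\tau>0$ and all $\zeta$.
\end{Lemma}

\begin{proof}
A class $\alpha\in\Lambda$ is the difference of a section and $\sigma$, up to a class from $B$. Translation by the negative of this section is an automorphism of $X$ over $B$. By the seesaw principle on the generic fibre, and because the fibres of $X\times_BX$ are integral, it acts on cohomology as $1+T_\alpha+b\kappa$ for some $b\in H^2(B)$. Its transpose is its inverse, so $b\kappa=T_\alpha^2/2$. Thus it acts as $\exp T_\alpha$.

Let $c(d,\nu)$ be the coefficient of $q^de^{2\pi i\nu(\zeta)}$, where $\nu\in\Lambda^\vee$. Invariance under this automorphism gives
\[
c\bigl(d+\nu(\alpha)+\tfrac12Q_k(\alpha,\alpha),\ \nu+Q_k(\alpha,\cdot)\bigr)=c(d,\nu)\circ\exp T_\alpha .
\]
We may assume that the series is nonzero. Since $d$ is bounded below, $Q_k$ is positive semidefinite, and every $\nu$ that occurs vanishes on its kernel. Let $\Lambda'$ be a complement to the kernel. The $\nu$ that occur fall into finitely many $\Lambda'$-orbits. Hence the series is a finite sum $\sum_jh_j(q)\theta_j(\tau,\zeta)$, where the $h_j$ are formal Laurent series in $q^{1/2}$ and the $\theta_j$ have the form
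\[
\sum_{\alpha\in\Lambda'}\mathsf p(\alpha)\,q^{\nu(\alpha)+Q_k(\alpha,\alpha)/2}\,e^{2\pi i(\nu(\zeta)+Q_k(\alpha,\zeta))}.
\]
Here $\nu$ runs over orbit representatives and $\mathsf p$ over finitely many monomials. The $\theta_j$ converge. Their Fourier coefficients show that they are linearly independent functions of $\zeta$ for each $\tau$.

By the divisor equation and Theorem \ref{thm:HAE}, every Taylor coefficient of $\Omega(\tau,\zeta)$ in $\zeta$ converges for $0<|q|<1$. Given $\tau_0$, choose Taylor coefficients on which the $\theta_j(\tau_0,\cdot)$ form an invertible matrix. By Cramer's rule each $h_j$ is the expansion of a meromorphic function on the unit disc which is regular at $\tau_0$. As $\tau_0$ is arbitrary, the $h_j$ converge for $0<|q|<1$.
\end{proof}

\subsection{The modular completion}

Put $\xi=2\pi i\zeta$. By the divisor equation, the term of order $j$ in $\zeta$ is the push-forward of $\Omega_{g,n+j,k}(\gamma,\xi,\dots,\xi)/j!$. Since $\wt(\xi)=0$, it is quasimodular of weight $\ell+j$. Let $d/dC_2$ act on these Taylor coefficients.

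\begin{Lemma}\label{lem:Taylor}
The theory $\Theta=\Omega(\tau,\zeta)$ satisfies
\[
\frac{d\Theta}{dC_2}=K(\Theta)-Q_k(\xi,\xi)\,\Theta-2\sum_i\Theta(\dots,T_\xi\gamma_i,\dots).
\]
\end{Lemma}

\begin{proof}
Push \eqref{eq:HAE} forward along the maps forgetting the insertions $\xi$. Boundary terms which remain stable give the boundary terms of $K(\Theta)$.

In any other boundary term, one side has genus zero and base degree zero, and carries at most one $\gamma_i$. It also carries the insertion $1$, so it contributes only if it is a constant map with three markings. The inputs $\xi,\gamma_i$ replace $\gamma_i$ by $2\kappa(\xi\gamma_i)$. The inputs $\xi,\xi$ produce a forgotten insertion $\kappa(\xi^2)$, which multiplies by $-Q_k(\xi,\xi)$.

The cotangent terms at the forgotten markings vanish, because $\kappa\xi=0$. At the marking $i$, the class $\psi_i$ differs from its pull-back by the boundary divisors described in (b). The input $\kappa\gamma_i$ comes from $B$, so again only a constant three-pointed piece contributes. It replaces $\gamma_i$ by $-2\xi\,\kappa\gamma_i$. Adding these terms proves the lemma.
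\end{proof}

\begin{Theorem}\label{thm:Jac}
Put $c_\tau=1/(8\pi\im\tau)$ and
\[
\widehat\Omega(\tau,\zeta)=\bigl(\Phi_{c_\tau}\Omega(\tau,\zeta)\bigr)\circ\exp T_{\im\zeta/\im\tau}.
\]
Let $\phi$ be the weight $\ell$ component of $\Delta^{-\mu}\widehat\Omega_{g,n,k}$. Then $\phi(\tau+1,\zeta)=\phi(\tau,\zeta)$, and for $\alpha,\alpha'\in\Lambda$,
\begin{align*}
\phi(-1/\tau,\zeta/\tau)&=\tau^{\ell-12\mu}\,e^{\pi iQ_k(\zeta,\zeta)/\tau}\,\phi(\tau,\zeta),\\
\phi(\tau,\zeta+\alpha\tau+\alpha')&=e^{-\pi i\tau Q_k(\alpha,\alpha)-2\pi iQ_k(\alpha,\zeta)}\,\phi(\tau,\zeta).
\end{align*}
\end{Theorem}

\begin{proof}
The three operators in Lemma \ref{lem:Taylor} generate commuting flows, because $Q_k$ is additive in $k$, $T_\xi1=0$, and $T_\xi\kappa=\kappa T_\xi=0$. So replacing $C_2$ by $C_2+c_\tau$ in every Taylor coefficient of $\Omega(\tau,\zeta)$ produces
\[
\widetilde\Omega=e^{-c_\tau Q_k(\xi,\xi)}\bigl(\Phi_{c_\tau}\Omega(\tau,\zeta)\bigr)\circ\exp(-2c_\tau T_\xi).
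\]
This converges by Lemma \ref{lem:conv}. The function $C_2+c_\tau$ is modular of weight two. Hence, under $(\tau,\zeta)\mapsto(-1/\tau,\zeta/\tau)$, the weight $\ell$ component of $\Delta^{-\mu}\widetilde\Omega$ is multiplied by $\tau^{\ell-12\mu}$. Now
\[
\widehat\Omega=\exp\Bigl(-\frac{\pi Q_k(\zeta,\zeta)}{2\im\tau}\Bigr)\,\widetilde\Omega\circ\exp T_\eta,\qquad
\eta=\frac{\im\zeta}{\im\tau}+2c_\tau\xi=\frac{i\bar\zeta}{2\im\tau}.
\]
The same substitution multiplies $\eta$ by $\tau$, which compensates for $T_\eta$ lowering the weight. It multiplies the scalar exponential by $e^{\pi iQ_k(\zeta,\zeta)/\tau}$. This proves the first displayed law.

Periodicity in $\tau$ and in $\alpha'$ is clear from the definition. The law for $\alpha\tau$ follows by conjugating the translation by $\alpha$ with the first law.
\end{proof}

The function $\phi$ is a polynomial in $c_\tau$ and $\im\zeta/\im\tau$, whose coefficients are holomorphic and have no negative powers of $q$. Thus its constant term $\Delta^{-\mu}\Omega_{g,n,k}(\tau,\zeta)$ is a quasi-Jacobi form of weight $\ell-12\mu$ and index $Q_k/2$. By \eqref{eq:K}, the term of $\widehat\Omega$ linear in $c_\tau$ is the right side of \eqref{eq:HAE}. The term linear in $\im\zeta/\im\tau$ is given by the operators $T_\alpha$. These are the modular and elliptic anomaly equations of \cite{OP2}.

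\end{document}
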